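\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Cl}{\mathrm{Cl}}

\title[Sharp entropy bounds for orientable surfaces in $\R^4$]{Sharp entropy bounds for orientable surfaces in four-space by the second eigenvalue of the Jacobi operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E10, 58J50; Secondary 53C24, 53C42.}
\keywords{Jacobi operator, second eigenvalue, entropy, self-shrinkers, higher codimension, Willmore energy.}

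\begin{document}

\begin{abstract}
We prove that the round sphere is the unique minimizer of the Colding--Minicozzi entropy among closed orientable surfaces in $\R^4$. We also prove that such a surface is a smoothly unknotted sphere whenever its entropy does not exceed that of the round cylinder, and that this threshold is sharp. These results extend two theorems of Bernstein and Wang to codimension two. As an application, we obtain a lower bound for the Willmore energy in $\R^4$ which holds for every positive genus.
\end{abstract}

\maketitle

\section{Introduction}

Sharp lower bounds for a geometric energy often rest on a classification of the critical points with few unstable directions. The best known example is the proof of the Willmore conjecture in $\Sp^3$ by Marques and Neves \cite{MN}, which uses Urbano's characterization of the Clifford torus \cite{Urbano}.

In higher codimension, Batista, Cavalcante, Mendes and Nunes \cite{BCMN} estimated the second eigenvalue of a scalar Jacobi operator by the Willmore energy, and characterized the Clifford and equilateral tori in this way. More recently, Ni and Wang \cite{NW} proved the Willmore conjecture for tori in every sphere. The works of Bernstein and Ketover \cite{BK} and of Carlotto, Li and Wang \cite{CLW} give the sharp Willmore bound in $\Sp^4$ when the normal Euler number is nonzero. None of these sharp energy bounds applies to an embedded orientable surface of genus two or more.

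In this paper, we obtain a sharp bound in codimension two, with no restriction on the genus, for another fundamental energy. The \textit{entropy} of a surface $\Sigma$, introduced by Colding and Minicozzi \cite{CM12}, is
\[
\E(\Sigma)=\sup_{y,\ \tau>0}F_{y,\tau}(\Sigma),\qquad
F_{y,\tau}(\Sigma)=\frac1{2\pi\tau}\int_\Sigma e^{-|x-y|^2/2\tau}\,dv .
\]
It is nonincreasing under mean curvature flow and bounds the density of every later singularity. For the round sphere and the round cylinder,
\[
\E(\Sp^2)=4/e\approx1.47,\qquad \E(\Sp^1\times\R)=\sqrt{2\pi/e}\approx1.52 .
\]

Colding, Ilmanen, Minicozzi and White \cite{CIMW} conjectured that the round sphere minimizes entropy among closed hypersurfaces. This was proved by Bernstein and Wang \cite{BW16} up to dimension six and by Zhu \cite{Zhu} in general. Bernstein and Wang \cite{BW17} also showed that a closed surface in $\R^3$ with entropy below that of the cylinder has genus zero. These arguments deform a self-shrinker towards one of its two sides, which is not possible in higher codimension. For the problem of low entropy in that setting, see \cite[Section 0.4.1]{CM20}. Related recent work treats self-shrinking two-spheres \cite{SW} and the stability of Lagrangian self-shrinkers \cite{Lag}. Our main result is the following.

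\begin{maintheorem}\label{main}
Let $\Sigma$ be a closed, connected, orientable surface immersed in $\R^4$. Then
\[
\E(\Sigma)\ge 4/e,
\]
with equality if and only if $\Sigma$ is a round sphere. Furthermore, if
\[
\E(\Sigma)\le\sqrt{2\pi/e},
\]
then $\Sigma$ is embedded and smoothly isotopic to a round sphere.
\end{maintheorem}

Thus every closed orientable surface of positive genus, and every smoothly knotted sphere, has more entropy than the cylinder. Thin tori show that the constant cannot be increased. We also obtain an estimate for the Willmore energy $\mathcal W(\Sigma)=\int_\Sigma|\vec H|^2dv$, where $\vec H=\frac12\operatorname{tr}\sigma$ and $\sigma$ is the second fundamental form.

\begin{maincorollary}\label{cor}
A closed, connected, orientable surface $\Sigma$ of positive genus immersed in $\R^4$ satisfies
\[
\mathcal W(\Sigma)\ge2\pi\big(1+\sqrt{2\pi/e}\big)>5\pi .
\]
\end{maincorollary}

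\begin{remark}
Corollary \ref{cor} falls short of the conjectured bound $2\pi^2$, which we do not prove. Our method also leaves open the analogue of Theorem \ref{main} for nonorientable surfaces and for codimension three or more.
\end{remark}

\begin{remark}
The proof has a spectral part and a parabolic part. In the first, the rotation of normal fields by a right angle goes back to Micallef \cite{Micallef}. The use of spinorial test fields together with an index count is adapted from the treatment of minimal surfaces in $\Sp^4$ in \cite{CLW}; we carry out the count with a deformed Dirac operator, in the spirit of \cite{Witten,VW}. The second part builds on the entropy-decreasing perturbations of \cite{CM12} and the density drop argument of Chodosh, Choi, Mantoulidis and Schulze \cite{CCMS}.
\end{remark}

{\bf Outline of the paper.}
Section \ref{pre} collects facts about Brakke flows and self-shrinkers of small entropy. In Section \ref{spec}, we study the second eigenvalue of the Jacobi operator of an orientable self-shrinker and use it to lower the entropy. Theorem \ref{main} is proved in Section \ref{flow}. Section \ref{exa} contains the examples showing sharpness and the proof of Corollary \ref{cor}.

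\section{Preliminaries}\label{pre}

\subsection{Oriented Brakke flows}

Surfaces will move with velocity $\vec H$, which is half the customary speed. We call an integral $2$-varifold in $\R^4$ \textit{oriented} if it is the sum of the varifold of a locally integral cycle and twice an integral varifold. By a theorem of White \cite{White09}, this property is preserved under varifold convergence with locally bounded first variation.

A \textit{flow} is an integral Brakke flow $(\mu_t)$ of bounded entropy whose varifold $V_t$ is oriented for almost every $t$. We use the following standard facts \cite{Huisken,Ilmanen,White97,White05}.

\begin{enumerate}
\item[(B1)] For $s<t$, we have $F_{y,\tau}(\mu_t)\le F_{y,\tau+t-s}(\mu_s)$. Hence the density $\Theta(z,T)=\lim_{s\uparrow T}F_{z,T-s}(\mu_s)$ exists and is upper semicontinuous.

\item[(B2)] Flows of uniformly bounded entropy subconverge to a flow, as measures at every time. For almost every $t$, a further subsequence converges as varifolds with locally bounded first variation. The latter comes from Fatou's lemma, so it holds for finitely many sequences at once.

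\item[(B3)] If $\Theta(z,T)>0$, the parabolic blow-ups at $(z,T)$ subconverge for $t<0$ to a flow $\sqrt{-t}\,\Gamma$ with $F_{0,1}(\Gamma)=\Theta(z,T)$. Here $\Gamma$ is an oriented \textit{self-shrinker}, that is,
\begin{equation}\label{shr}
2\vec H=-x^\perp .
\end{equation}
We call $\Gamma$ a \textit{tangent shrinker}. Blow-downs of ancient flows have the same form, or vanish.

\item[(B4)] There is $\varepsilon_0>0$ such that smooth flows satisfy interior curvature estimates wherever their Gaussian density ratios are at most $1+\varepsilon_0$. In particular, a closed surface $M$ with $F_{y,\tau}(M)\le1+\varepsilon_0$ for all $y$ and all $\tau\le T$ flows smoothly on $[0,T)$. Also, a smooth nonflat self-shrinker has entropy greater than $1+\varepsilon_0$.
\end{enumerate}

\subsection{Self-shrinkers of small entropy}

Let $\Gamma$ be a self-shrinker of finite entropy. Applying (B1) to $\sqrt{-t}\,\Gamma$, we see that
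\begin{equation}\label{path}
s\longmapsto F_{sy,\,1+as^2}(\Gamma)\quad\text{is nonincreasing}
\end{equation}
for $s\ge0$, as long as $1+as^2>0$. Therefore $\E(\Gamma)=F_{0,1}(\Gamma)$. If $F_{y,1+a}(\Gamma)=\E(\Gamma)$, the equality case of the monotonicity formula gives $y^\perp\equiv0$ and $a\,x^\perp\equiv0$ (cf.\ \cite[Lemma 7.10]{CM12}). So $(0,1)$ is the only maximum point when $\Gamma$ is smooth and does not split off a line.

For the rest of the paper, fix $\Lambda<\sqrt{2\pi/e}$.

\begin{lemma}\label{low}
Every nonzero oriented self-shrinker $\Gamma$ with $\E(\Gamma)\le\Lambda$ is a smooth, connected, orientable, properly embedded surface with multiplicity one and bounded second fundamental form. If it splits off a line, it is a plane. The set $\mathcal S$ of the nonflat ones is compact under smooth local convergence, and $\E$ is continuous on $\mathcal S$.
\end{lemma}

\begin{proof}
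A tangent cone of $\Gamma$ is stationary and oriented, with all densities less than $2$. Its link is a geodesic net. At each vertex, the number of edges, counted with multiplicity, is even and less than $4$. Hence the cone is a plane of multiplicity one, and $\Gamma$ is smooth by Allard's theorem. The associated cycle has multiplicity one and orients $\Gamma$. Each component contributes at least $1$ to $F_{0,1}(\Gamma)$, so there is only one.

If $\Gamma$ splits off a line, its cross-section is an embedded shrinking curve. Such a curve is planar, by uniqueness for its ordinary differential equation, and is therefore a line or a circle \cite{AL}. The circle is excluded by the choice of $\Lambda$.

Next, let $x_j\in\Gamma$ with $|x_j|\to\infty$. The flows $\sqrt{-t}\,\Gamma-x_j$ are invariant under parabolic dilations about $(-x_j,0)$, so they subconverge to a flow invariant along a line. By the previous paragraph, its blow-down is a plane or zero. Thus the limit has entropy at most $1$, and (B4) bounds $|\sigma|(x_j)$.

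Finally, a varifold limit of elements of $\mathcal S$ is an oriented self-shrinker with entropy at most $\Lambda$, and the convergence is smooth by Allard's theorem. The area ratios are uniformly bounded, so $F_{0,1}$ converges. The limit is nonflat by (B4).
\end{proof}

\section{Spectral characterization of orientable self-shrinkers in $\R^4$}\label{spec}

In this section, $\Gamma\subset\R^4$ is a smooth, connected, orientable, properly embedded self-shrinker with finite entropy and bounded second fundamental form. Integrals and $L^2$ norms refer to the measure $e^{-|x|^2/2}dv$.

\subsection{The Jacobi operator}

Let $e_1,e_2$ be a local orthonormal tangent frame, and write $\sigma_{ij}=\sigma(e_i,e_j)$. The second variation of $F_{0,1}$ along a normal field $V$ is $\frac1{2\pi}\int\langle LV,V\rangle$, where
\[
L=-\Delta^\perp+\nabla^\perp_{x^T}-B-1,\qquad BV=\sum_{i,j}\langle\sigma_{ij},V\rangle\,\sigma_{ij}.
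\]
This operator has discrete spectrum $\lambda_1(L)\le\lambda_2(L)\le\cdots$, and
\begin{equation}\label{eig}
Lx^\perp=-2x^\perp,\qquad Ly^\perp=-y^\perp\quad(y\in\R^4);
\end{equation}
see \cite{ALW,CM20}. We write
\[
Q(V)=\int|\nabla^\perp V|^2-\langle BV,V\rangle
\]
for the quadratic form of $L+1$.

\begin{theorem}\label{second}
We have $\lambda_2(L)\le-1$. If $\lambda_2(L)=-1$, then $\Gamma$ is a plane, a round sphere or a round cylinder.
\end{theorem}

The proof requires two lemmas.

\subsection{Test fields from the Clifford algebra}

Let $\Cl$ be the Clifford algebra of $\R^4$ with $v^2=|v|^2$, identified with the Euclidean space $\Lambda^*\R^4$. Left multiplication by a vector $v$ is the symmetric operator $v\wedge{}+\iota_v$. We also use the skew operator $\hat v=v\wedge{}-\iota_v$. It anticommutes with left multiplication by any vector, and $\hat v\hat w+\hat w\hat v=-2\langle v,w\rangle$.

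For $\Psi:\Gamma\to\Cl$, set
\[
\mathcal D\Psi=\sum_ie_i\,\partial_i\Psi,\qquad D=\mathcal D-\tfrac12x,\qquad P=D+\tfrac12\hat x=\mathcal D-\iota_x .
\]
By \eqref{shr}, the formal adjoint of $\mathcal D$ is $-\mathcal D-2\vec H+x^T=-\mathcal D+x$. Hence $D$ and $P$ are formally skew-adjoint. Let $\mathcal H$ be the completion of $C_c^\infty(\Gamma;\Cl)$ in the norm $\|D\Psi\|+\|(1+|x|)\Psi\|$. It contains the constants.

Let $\nu_1,\nu_2$ be a positive local orthonormal normal frame. Since $\Gamma$ is orientable, the product $\omega=\nu_1\nu_2$ and the rotation $J$ of the normal bundle by $\pi/2$ are globally defined. To $\Psi$ we associate
\[
V_\Psi=\nu_1\otimes\nu_1\Psi+\nu_2\otimes\nu_2\Psi .
\]
Its components in an orthonormal basis of $\Cl$ are sixteen normal fields. Let $\Q(\Psi)$ be the sum of the values of $Q$ on them.

\begin{lemma}\label{identity}
For $\Psi\in\mathcal H$, the components of $V_\Psi$ lie in the form domain of $L$, and
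\begin{equation}\label{key}
\tfrac12\Q(\Psi)=\|D\Psi\|^2+\tfrac14\|x\Psi\|^2-\|\Psi\|^2=\|P\Psi\|^2-\sum_i\|\iota_{e_i}\Psi\|^2 .
\end{equation}
Moreover, $\Q(\Psi+\omega c)=\Q(\Psi)$ for every constant $c\in\Cl$.
\end{lemma}

\begin{proof}
As $\sigma$ is bounded, it suffices to prove \eqref{key} for smooth compactly supported $\Psi$. We compute in frames which are parallel at a given point. Then
\[
\nabla_i^\perp V_\Psi=\sum_\alpha\nu_\alpha\otimes\Big(\nu_\alpha\partial_i\Psi-\sum_j\langle\sigma_{ij},\nu_\alpha\rangle e_j\Psi\Big),
\]
so that
\[
|\nabla^\perp V_\Psi|^2=2|d\Psi|^2-2\sum_{i,j}\langle e_j\sigma_{ij}\partial_i\Psi,\Psi\rangle+|\sigma|^2|\Psi|^2 .
\]
The last term equals $\sum_{i,j}|\sigma_{ij}\Psi|^2=\langle BV_\Psi,V_\Psi\rangle$. Since $\mathcal D^2=\Delta+\sum_{i,j}e_j\sigma_{ij}\partial_i$, we get
\[
\tfrac12\Q(\Psi)=\int\tfrac12\Delta|\Psi|^2-\langle\mathcal D^2\Psi,\Psi\rangle .
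\]
Now \eqref{shr} gives $\Delta e^{-|x|^2/2}=(|x|^2-2)e^{-|x|^2/2}$, while
\[
-\int\langle\mathcal D^2\Psi,\Psi\rangle=\int\langle\mathcal D\Psi,(\mathcal D-x)\Psi\rangle=\|D\Psi\|^2-\tfrac14\|x\Psi\|^2 .
\]
This proves the first equality. The second follows from $\hat x^2=-|x|^2$ and
\[
D\hat x+\hat xD=\sum_ie_i\hat e_i=2-2\sum_ie_i\wedge\iota_{e_i}.
\]

Next, we have
\[
\mathcal D(\omega\Psi)-\omega\mathcal D\Psi=-2\vec H\omega\Psi=x^\perp\omega\Psi,\qquad x\omega-\omega x=2x^\perp\omega .
\]
Thus $D$ commutes with the isometry $\omega$, and $\Q(\omega\Psi)=\Q(\Psi)$ by \eqref{key}. For constant $c$, the components of $V_c$ have the form $y^\perp$, so they lie in the kernel of $L+1$. Since $\omega^2=-1$, we conclude that
\[
\Q(\Psi+\omega c)=\Q(\omega\Psi-c)=\Q(\omega\Psi)=\Q(\Psi).\qedhere
\]
\end{proof}

\begin{lemma}\label{odd}
There is a nonzero smooth $\Psi\in\mathcal H$ with values in $\Lambda^1\R^4\oplus\Lambda^3\R^4$ such that $P\Psi=0$.
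\end{lemma}

\begin{proof}
Let $K\subset\Sp^3$ be the closed set of limits of $x/|x|$ as $x\to\infty$ in $\Gamma$. By \eqref{shr}, $|x^\perp|$ is bounded. Hence, for large $R$, following a gradient line of $|x|$ inwards to radius $R$ changes $x/|x|$ by $O(1/R)$. It follows that the cone over $K$ lies within a bounded distance of $\Gamma$. Since $\Gamma$ has bounded curvature and quadratic area growth, such a neighborhood of $\Gamma$ has volume $O(R^2)$ in the ball of radius $R$. So $K$ has measure zero, and we can choose a unit vector $u$ with $\pm u\notin K$.

For $s\in[0,1]$, put $Y_s=x-s\langle x,u\rangle u$ and $P_s=D+\frac12\hat Y_s$. The fields $Y_s$ are uniformly Lipschitz, and $|Y_s|\ge c|x|$ outside a compact set, for some $c>0$. Moreover,
\[
\|P_s\Psi\|^2=\|D\Psi\|^2+\tfrac14\|Y_s\Psi\|^2+O(\|\Psi\|^2).
\]
Each $P_s$ is of Dirac type on a complete surface, and is thus essentially skew-adjoint. By the estimate above, its domain is $\mathcal H$, which embeds compactly in $L^2$ by ellipticity and the weight $|x|$. Therefore the maps $P_s:\mathcal H^{\rm even}\to(L^2)^{\rm odd}$ form a continuous Fredholm family, and
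\[
\dim(\ker P_s)^{\rm even}-\dim(\ker P_s)^{\rm odd}
\]
does not depend on $s$. At $s=1$ this number is zero, because $\hat u$ reverses parity and anticommutes with $P_1$. At $s=0$ the even kernel contains the constant $1$. Hence the odd kernel of $P=P_0$ is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
The fields $y^\perp$ span a space of dimension at least two, so $\lambda_2(L)\le-1$ by \eqref{eig}. Suppose that equality holds and that $\Gamma$ is not a plane. Then $x^\perp\not\equiv0$ spans the first eigenspace, and
\begin{equation}\label{pos}
Q(V)\ge0\quad\text{whenever}\quad\int\langle V,x^\perp\rangle=0,
\end{equation}
with equality only if $(L+1)V=0$. All components of $V_\Psi$ satisfy this constraint exactly when $\int x^\perp\Psi=0$ in $\Cl$. Consider the vector
\[
\gamma=\int x^\perp\omega=\int Jx^\perp\in\R^4 .
\]

We claim that $\gamma\ne0$. Otherwise \eqref{pos} applies to the components of $V_\omega$, which span the fields $Jy^\perp$. Since $\Q(\omega)=0$ by Lemma \ref{identity}, we get $(L+1)Jy^\perp=0$ for every $y\in\R^4$. As $J$ is parallel, comparison with \eqref{eig} gives $BJ=JB$. But then $Jx^\perp$ is a second eigenfield with eigenvalue $-2$, a contradiction.

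Thus $\gamma$ is invertible in $\Cl$. Given any $\Psi\in\mathcal H$, put $c=-\gamma^{-1}\int x^\perp\Psi$. Then $\int x^\perp(\Psi+\omega c)=0$, and so
\[
\Q(\Psi)=\Q(\Psi+\omega c)\ge0 .
\]
Apply this to the solution given by Lemma \ref{odd}. By \eqref{key}, it satisfies $\iota_{e_1}\Psi=\iota_{e_2}\Psi=0$. Hence $\Psi$ is an odd form on the normal plane, that is, a normal vector field. For such a field,
\[
0=P\Psi=\sum_ie_i\wedge\nabla_i^\perp\Psi-\langle2\vec H+x,\Psi\rangle=\sum_ie_i\wedge\nabla_i^\perp\Psi ,
\]
so $\Psi$ is parallel.

Some unit field $w$ in the span of $\Psi$ and $J\Psi$ satisfies $\int\langle w,x^\perp\rangle=0$. Then \eqref{pos} reads $-\int|\langle\sigma,w\rangle|^2\ge0$. Therefore $w$ is a constant vector, and $\langle x,w\rangle=-2\langle\vec H,w\rangle=0$. So $\Gamma$ lies in a hyperplane. There its mean curvature is a first eigenfunction of the scalar Jacobi operator, and does not vanish. By \cite[Theorem 0.17]{CM12}, a complete embedded self-shrinker in $\R^3$ with polynomial area growth and positive mean curvature is a round sphere or a round cylinder.
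\end{proof}

\subsection{Lowering the entropy}

Fix $\ell>1$ with $\ell^4=1+\varepsilon_0/2$. By a \textit{small deformation} we mean a compactly supported $\ell$-bi-Lipschitz diffeomorphism of $\R^4$ which is isotopic to the identity through compactly supported diffeomorphisms.

\begin{proposition}\label{drop}
Let $\mathcal C\subset\mathcal S$ be a compact set containing no round sphere. There is $\delta\in(0,\varepsilon_0/2)$ such that every $\Gamma\in\mathcal C$ has the following properties:
\begin{enumerate}
\item[(i)] $F_{y,1+a}(\Gamma)\le\E(\Gamma)-2\delta$ whenever $a\ge0$ and $|y|^2+a=1$;
\item[(ii)] $\E(\phi(\Gamma))\le\E(\Gamma)-2\delta$ for some small deformation $\phi$.
\end{enumerate}
The same holds if $\mathcal C$ consists of one closed, connected, orientable, embedded self-shrinker which is not round.
\end{proposition}

\begin{proof}
No $\Gamma\in\mathcal C$ splits off a line, so $(0,1)$ is the only maximum point of $F_{y,\tau}(\Gamma)$. By compactness, this gives (i).

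Fix $\Gamma\in\mathcal C$. Theorem \ref{second} provides an eigenfield orthogonal to $x^\perp$ with eigenvalue less than $-1$. Together with $x^\perp$ and the fields $y^\perp$, it spans a six-dimensional space on which the second variation is negative definite. This remains true when we replace the eigenfield by a nearby compactly supported field $V$. Let $\phi_s$ be the flow of a compactly supported extension of $V$ to $\R^4$, and set
\[
G(s,y,\tau)=F_{y,\tau}(\phi_s(\Gamma))=F_{0,1}\big(\tau^{-1/2}(\phi_s(\Gamma)-y)\big).
\]
The point $(0,0,1)$ is critical for $G$, and the Hessian there is the second variation on this six-dimensional space. So it is a strict local maximum.

We now control $G$ away from compact sets, allowing $\Gamma$ to vary. Let $m<\E(\Gamma)$ be the maximum of $F_{y,\tau}(\Gamma)$ on $\{|y|^2+|\tau-1|=1/2\}$. Suppose that $\Gamma_j\to\Gamma$ in $\mathcal C$, that $s_j$ is bounded, and that $(y_j,\tau_j)$ leaves every compact subset of $\R^4\times(0,\infty)$. Then
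\begin{equation}\label{far}
\limsup_jF_{y_j,\tau_j}(\phi_{s_j}(\Gamma_j))\le\max\{1,m\}<\E(\Gamma).
\end{equation}
Indeed, if $y_j$ is bounded and $\tau_j\to0$, smooth convergence gives the bound $1$. If $|y_j|^2+\tau_j\to\infty$, the effect of $\phi_{s_j}$ tends to zero, and \eqref{path} gives the bound $m$.

The strict local maximum, the uniqueness of the maximum point at $s=0$, and \eqref{far} show that $\E(\phi_s(\Gamma))<\E(\Gamma)$ for small $s\ne0$. Fix such an $s$ for which $\phi_s$ is a small deformation. By \eqref{far} again, the same $\phi_s$ lowers the entropy by a definite amount on a neighborhood of $\Gamma$ in $\mathcal C$. Compactness gives (ii).
\end{proof}

\section{Entropy and topology of closed surfaces in $\R^4$}\label{flow}

A closed surface of entropy less than $2$ is embedded. Let $\K$ be a smooth isotopy class of closed, connected, orientable, embedded surfaces in $\R^4$. Our plan is to continue a flow through its unstable singularities while keeping its slices well approximated by members of $\K$.

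\subsection{Flows shadowed by an isotopy class}

Let $(\mu_t)_{0\le t<T}$ be a flow supported in a fixed ball. We say that it is \textit{shadowed} by $\K$ if almost every $t$ has the following property. For each $s<t$, there are $M_k\in\K$ converging to $V_t$ as varifolds, such that
\begin{equation}\label{shadow}
F_{y,\tau}(M_k)\le F_{y,\tau+t-s}(\mu_s)+1/k\qquad\text{for all }y\in\R^4,\ \tau>0 .
\end{equation}
This inequality prevents the $M_k$ from hiding topology at small scales near a regular point of the flow.

By (B1), it is enough to check \eqref{shadow} for $s$ close to $t$. A smooth flow starting in $\K$ is shadowed. A limit, as in (B2), of shadowed flows supported in a common ball is again shadowed. This follows by a diagonal argument, since the right-hand sides of \eqref{shadow} converge uniformly in $(y,\tau)$.

\begin{lemma}\label{approx}
Let $(\mu_t)_{0\le t<T}$ be shadowed by $\K$, and let $Z$ be a finite set of points $z$ with $0<\Theta(z,T)\le\Lambda$. There are $r_j\to0$, surfaces $M_j\in\K$ contained in a fixed ball, and tangent shrinkers $\Gamma_z$ at $(z,T)$ such that, with $M_{j,z}=r_j^{-1}(M_j-z)$:
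\begin{enumerate}
\item[(a)] $M_j\to\lim_{t\uparrow T}\mu_t$ as measures, and $M_{j,z}\to\Gamma_z$ as varifolds;
\item[(b)] for all $y$, $\tau$ and $0\le s\le T-(1+1/j)r_j^2$,
\[
F_{y,\tau}(M_j)\le F_{y,\,\tau+T-r_j^2-s}(\mu_s)+1/j;
\]
\item[(c)] if $y_j\to y$ and $\tau_j\to0$, then $\limsup_jF_{y_j,\tau_j}(M_{j,z})$ is at most $1$, and is zero if $y\notin\Gamma_z$.
\end{enumerate}
Moreover, if $\Gamma_z$ is compact, then $\Gamma_z\in\K$.
\end{lemma}

\begin{proof}
Choose scales along which the blow-ups at all points of $Z$ converge. By (B2), we may multiply the scales by a suitable constant and pass to a subsequence $r_j$ so that two things hold: the times $T-r_j^2$ have the shadowing property, and the rescaled slices at these times converge to $\Gamma_z$ as varifolds. Taking $M_j$ from \eqref{shadow} with $k$ sufficiently large gives (a) and (b).

At a point $y\in M_j$, we have $F_{y,\tau}(M_j)\to1$ as $\tau\to0$. So (b) with $s=0$ confines the $M_j$ to a fixed ball. It also bounds their entropy uniformly. Taking $s=T-(1+\eta)r_j^2$ in (b) bounds the upper limit in (c) by $F_{y,\eta}(\sqrt{1+\eta}\,\Gamma_z)$. Since $\Gamma_z$ is smooth with multiplicity one, (c) follows as $\eta\to0$.

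Suppose now that $\Gamma_z$ is compact. By (c), every accumulation point of the $M_{j,z}$ lies on $\Gamma_z$. As these surfaces are connected, they converge to $\Gamma_z$ in the Hausdorff distance. Choose $\tau_j\to0$ so slowly that this distance is $o(\sqrt{\tau_j})$, and that the dilations of $M_{j,z}$ by $\tau_j^{-1/2}$ about any points of $\Gamma_z$ subconverge to tangent planes of multiplicity one.

By (c) and (B4), $M_{j,z}$ flows smoothly for time $\tau_j$, with uniform curvature estimates after this dilation. By (B1), the evolved surface lies within $O(\sqrt{\tau_j})$ of $\Gamma_z$, and each of its dilated limits is contained in the corresponding tangent plane, with multiplicity one. For large $j$, it is therefore a normal graph over a nonempty open and closed subset of $\Gamma_z$. Hence $\Gamma_z\in\K$.
\end{proof}

\subsection{Passing through unstable singularities}

\begin{proposition}\label{pass}
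Let $\mathcal C\subset\mathcal S$ be a compact set containing no round sphere. If $\K$ contains a surface of entropy at most $\Lambda$, then some flow shadowed by $\K$ has a tangent shrinker in $\mathcal S\setminus\mathcal C$ at its final time.
\end{proposition}

\begin{proof}
Suppose not, and let $\delta$ be given by Proposition \ref{drop}. For $\theta\le\Lambda$, consider the following statement.

\smallskip
\noindent$(*)_\theta$\quad\textit{If $M\in\K$ satisfies $F_{y,\tau}(M)\le\theta$ for all $y$ and all $\tau\le T_0$, then there is a shadowed flow on $[0,T_0)$ starting at $M$.}
\smallskip

The statement $(*)_\Lambda$ is false. Otherwise a surface $M\in\K$ with $\E(M)\le\Lambda$ would have shadowed flows on arbitrarily long intervals. Letting $\tau\to0$ in \eqref{shadow}, with $s=0$ and $y\in M_k$, would give $1\le|M|/(2\pi t)$ for arbitrarily large $t$.

On the other hand, $(*)_\theta$ holds for $\theta\le1+\varepsilon_0$, by (B4). We reach a contradiction by proving that $(*)_{\theta-\delta}$ implies $(*)_\theta$ whenever $1+\varepsilon_0<\theta\le\Lambda$.

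Let $M$ be as in $(*)_\theta$. By short-time existence and Zorn's lemma, there is a shadowed flow $(\mu_t)_{0\le t<T}$ starting at $M$ which is maximal among those with $T\le T_0$. Assume that $T<T_0$. We will extend it.

\smallskip
\noindent\textbf{Step 1: The points of high density.}
By (B1), $\Theta(\cdot,T)\le\theta$. The set
\[
Z=\{z:\Theta(z,T)\ge\theta-\delta\}
\]
is compact. Since $\theta-\delta>1$, every tangent shrinker at a point of $Z$ is nonflat, and thus belongs to $\mathcal C$.

Let $z\in Z$, let $y_j\to z$ with $y_j\ne z$, and put $\rho_j=|y_j-z|$. Along a subsequence,
\[
\Theta(y_j,T)\le F_{y_j,\rho_j^2}(\mu_{T-\rho_j^2})\longrightarrow F_{y,1}(\Gamma),
\]
where $|y|=1$ and $\Gamma$ is a tangent shrinker at $(z,T)$. The limit is at most $\theta-2\delta$, by Proposition \ref{drop}(i). Hence $Z$ is discrete, and so finite.

\smallskip
\noindent\textbf{Step 2: The density drop.}
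Take $r_j$, $M_j$ and $\Gamma_z$ from Lemma \ref{approx}, and let $\phi_z$ be the small deformation given by Proposition \ref{drop}(ii) for $\Gamma_z$. For large $j$, the maps
\[
x\longmapsto z+r_j\,\phi_z\big((x-z)/r_j\big),\qquad z\in Z,
\]
have disjoint supports. Let $M_j'\in\K$ be the image of $M_j$ under all of them. The modified pieces have diameter $O(r_j)$ and area $O(r_j^2)$. We claim that there is $d>0$ such that, for all large $j$,
\begin{equation}\label{claim}
F_{y,\tau}(M_j')\le\theta-\delta\qquad\text{for all }y\in\R^4,\ \tau\le d .
\end{equation}

If not, along a subsequence we have $F_{y_j,\tau_j}(M_j')>\theta-\delta$ with $\tau_j\to0$. The points $y_j$ are bounded, so we may assume that $y_j\to z$. Put $\rho_j^2=|y_j-z|^2+\tau_j$. After passing to a further subsequence, one of three cases occurs.

\smallskip
\noindent\textit{Case 1: $z\notin Z$.} The modified pieces contribute $o(1)$. By Lemma \ref{approx}(b), the upper limit of $F_{y_j,\tau_j}(M_j')$ is at most $F_{z,T-s}(\mu_s)$ for every $s<T$. It is therefore at most $\Theta(z,T)<\theta-\delta$.

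\smallskip
\noindent\textit{Case 2: $z\in Z$ and $\rho_j/r_j\to\infty$.} The Gaussian kernel is $O(\rho_j^{-2})$ on the modified pieces, so again they contribute $o(1)$. Lemma \ref{approx}(b) with $s=T-\rho_j^2$ gives, along a subsequence,
\[
F_{y_j,\tau_j}(M_j')\le F_{y_j,\,\tau_j+\rho_j^2-r_j^2}(\mu_{T-\rho_j^2})+o(1)\longrightarrow F_{y,1+a}(\Gamma).
\]
Here $\Gamma$ is some tangent shrinker at $(z,T)$, $a\ge0$ and $|y|^2+a=1$. The limit is at most $\theta-2\delta$, by Proposition \ref{drop}(i).

\smallskip
\noindent\textit{Case 3: $z\in Z$, $(y_j-z)/r_j\to y$ and $\tau_j/r_j^2\to\tau$.} If $\tau>0$, varifold convergence and the uniform area ratio bound give
\[
F_{y_j,\tau_j}(M_j')\longrightarrow F_{y,\tau}(\phi_z(\Gamma_z))\le\theta-2\delta .
\]
If $\tau=0$, we use that $F_{\phi(p),\eta}(\phi(N))\le\ell^4F_{p,\ell^2\eta}(N)$ for any surface $N$ and any $\ell$-bi-Lipschitz map $\phi$. By Lemma \ref{approx}(c), the upper limit is then at most $\ell^4=1+\varepsilon_0/2<\theta-\delta$.

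\smallskip
Each case gives a contradiction, and \eqref{claim} is proved.

\smallskip
\noindent\textbf{Step 3: The extension.}
By \eqref{claim} and $(*)_{\theta-\delta}$, there are shadowed flows on $[0,d)$ starting at the $M_j'$. They have uniformly bounded entropy, and they stay in a fixed ball by comparison with spheres. A subsequence converges to a shadowed flow on $[0,d)$. By Lemma \ref{approx}(a), its initial measure is $\lim_{t\uparrow T}\mu_t$. Appending it to $(\mu_t)$, we obtain a shadowed flow on $[0,T+d)$, contrary to maximality. Thus $T=T_0$, and $(*)_\theta$ holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\E(\Sigma)\le\sqrt{2\pi/e}$. Then $\Sigma$ is embedded. Let $\K$ be its isotopy class.

Suppose first that $\E(\Sigma)<4/e$, and take $\Lambda=\E(\Sigma)$. Then $\mathcal S$ contains no round sphere, and Proposition \ref{pass} with $\mathcal C=\mathcal S$ gives a contradiction. Hence $\E(\Sigma)\ge4/e$.

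Suppose next that $\Lambda=\E(\Sigma)<\sqrt{2\pi/e}$. Let $\mathcal U\subset\mathcal S$ consist of the closed shrinkers which are isotopic to a round sphere. It is open, because convergence in $\mathcal S$ is smooth and all elements of $\mathcal S$ are connected. By Proposition \ref{pass} with $\mathcal C=\mathcal S\setminus\mathcal U$, some shadowed flow has a tangent shrinker in $\mathcal U$. The proof of Lemma \ref{approx} applies along the scales defining this shrinker, so it belongs to $\K$. Thus $\Sigma$ is isotopic to a round sphere.

To settle both borderline cases, it suffices to show that if $\Sigma$ is not round, then $\K$ contains a surface of strictly smaller entropy. Let $\Sigma_t$ be the smooth flow of $\Sigma$, for small $t>0$. Since $\Sigma_t$ is closed and embedded with $\E(\Sigma_t)>1$, its entropy is attained at some $(y,\tau)$. Either $\E(\Sigma_t)<\E(\Sigma)$, or equality holds in the monotonicity formula. In the second case, $\Sigma$ is a self-shrinker up to translation and scaling, and the last assertion of Proposition \ref{drop} applies.
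\end{proof}

\section{Examples of thin tori and an estimate for the Willmore energy}\label{exa}

\subsection{Thin tori}

Let $\mathbb T_r\subset\R^3$ be the tube of radius $r$ about a unit circle. Consider $r_j\to0$ and arbitrary $(y_j,\tau_j)$. A ball of radius $\rho$ contains area at most $Cr\rho$ of $\mathbb T_r$. Hence $F_{y_j,\tau_j}(\mathbb T_{r_j})\to0$ if $\tau_j/r_j^2\to\infty$. Otherwise, the surfaces $\tau_j^{-1/2}(\mathbb T_{r_j}-y_j)$ subconverge, with bounded area ratios, to a round cylinder, a plane or the empty set. Cylinders of every radius occur in this way. Therefore
\[
\lim_{r\to0}\E(\mathbb T_r)=\sqrt{2\pi/e}.
\]
By Theorem \ref{main}, this number is the infimum of the entropy over all closed orientable surfaces of positive genus in $\R^4$, and the infimum is not attained.

\subsection{Proof of Corollary \ref{cor}}

Let $M$ be a closed surface, and put $s=|x|^2/2$ and $\psi(s)=(1-e^{-s})/s$. Then $\psi'<0$ and
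\[
\operatorname{div}_M(\psi x)=2e^{-s}+|\psi'|\,|x^\perp|^2 .
\]
The integral of the left-hand side is $-2\int_M\psi\langle\vec H,x^\perp\rangle\,dv$. Completing the square, and then translating and scaling, we obtain
\begin{equation}\label{will}
4\pi F_{y,\tau}(M)\le\int_Mh\Big(\frac{|x-y|^2}{2\tau}\Big)|\vec H|^2\,dv,\qquad
h=\frac{\psi^2}{|\psi'|}=\frac{(1-e^{-s})^2}{1-e^{-s}-se^{-s}} .
\end{equation}
Here $h(s)\to1$ as $s\to\infty$, and $h\le2$ because $s\le\sinh s$.

If $\Sigma$ is not embedded, then $\mathcal W(\Sigma)\ge8\pi$ by the Li--Yau inequality \cite{LY}. Otherwise, invert $\Sigma$ at points approaching it along a normal line, and rescale. The resulting surfaces $M_j$ stay in a fixed ball and converge smoothly, away from one point, to a round sphere. They all have energy $\mathcal W(\Sigma)$, so the energy concentrating at that point is $\mathcal W(\Sigma)-4\pi$. By \eqref{will}, their area ratios are bounded, and thus they converge to the sphere as measures.

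If $\tau_j$ is bounded away from zero, then $\limsup_j F_{y_j,\tau_j}(M_j)\le4/e$. If $\tau_j\to0$, then \eqref{will} gives
\[
\limsup_j4\pi F_{y_j,\tau_j}(M_j)\le4\pi+2\big(\mathcal W(\Sigma)-4\pi\big).
\]
By Theorem \ref{main}, $\E(M_j)>\sqrt{2\pi/e}>4/e$. We conclude that $2\mathcal W(\Sigma)-4\pi\ge4\pi\sqrt{2\pi/e}$. \qed

\end{document}
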